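# Zariski-dense surface subgroups in all nonuniform arithmetic lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible nonuniform arithmetic lattice in a semisimple Lie group, apart from the virtually free lattices in $\mathrm{PSL}_2(\mathbb R)$, contains a Zariski-dense closed surface subgroup. In particular, this holds for every irreducible nonuniform lattice of higher rank. We also show that $\mathrm{Sp}_{2n}(\mathbb Z)$ contains the image of a Zariski-dense maximal representation for every $n\ge 2$, and we treat the uniform arithmetic lattices in absolutely simple real groups of types $B$, $C$, $G_2$, $F_4$ and $E_8$.

## 1. Introduction

A *surface group* is the fundamental group of a closed orientable surface of genus at least two. Every irreducible lattice in a semisimple real algebraic group that is not $\mathrm{PSL}_2(\mathbb R)$ up to compact groups is expected to contain a Zariski-dense surface group; see [ADLM, §1.1]. Such a subgroup has infinite index by strong rigidity, so it is *thin*. We prove this expectation for all nonuniform arithmetic lattices.

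### Previous results

Surface subgroups of many uniform lattices were constructed by Kahn–Markovic [KM], Hamenstädt [H], Kahn–Labourie–Mozes [KLM], Kahn–Rao [KR], Audibert [A2] and Luo–Yu [LY].

For nonuniform lattices, the main known cases of Zariski-dense surface subgroups are the following.

- All nonuniform lattices in $\mathrm{SO}(3,1)$, by Cooper–Long–Reid [CLR].
- One lattice in each $\mathrm{SO}(n,1)$, by Douba [D], and then all nonuniform arithmetic lattices in $\mathrm{SO}(n,1)$, $n\geq 4$, by Edelman-Muñoz–Zshornack [EZ]. These surface groups contain parabolics.
- $\mathrm{SL}_n(\mathbb Z)$ for $n\ge3$, by Audibert–Douba–Lee–Marquis [ADLM], after earlier cases in [LRT, LT] and elsewhere.
- Many nonuniform lattices in split groups, including all those in $\mathrm{SL}_p(\mathbb R)$ for $p$ an odd prime, by Audibert [A1].
- All lattices in $\mathrm{Sp}_{2n}(\mathbb R)$, $n\ge2$, except those commensurable up to conjugacy with $\mathrm{Sp}_{2n}(\mathbb Z)$ for $n$ odd, by Audibert [A3].

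### New results

We call a subgroup of $G(\mathbb R)$ *Anosov* if it is projective Anosov in some linear representation of $G(\mathbb R)$; see §2. Such a subgroup has no nontrivial unipotent elements.

**Theorem A.** *Let $G$ be a simply connected, almost $\mathbb Q$-simple, $\mathbb Q$-isotropic algebraic group that is not isomorphic to $\mathrm{SL}_2$. Every arithmetic subgroup of $G(\mathbb Q)$ contains a Zariski-dense Anosov surface group.*

**Corollary B.** *Let $\mathcal G\not\cong \mathrm{PSL}_2(\mathbb R)$ be a connected semisimple Lie group with trivial centre and no compact factors. Every irreducible nonuniform arithmetic lattice in $\mathcal G$ contains a Zariski-dense surface group.*

By the theorems of Margulis, Corlette and Gromov–Schoen, arithmeticity is automatic unless $\mathcal G$ is locally isomorphic to $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$; see [M]. Thus Corollary B settles the nonuniform problem in higher rank, in $\mathrm{Sp}(n,1)$ for $n\geq 2$, and in $F_4^{-20}$. It also covers all Picard modular groups.

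One ingredient of the proof is of independent interest.

**Theorem C.** *Let $K\neq\mathbb Q$ be a number field with a real place. There is a surface group $\Sigma_0<\mathrm{SL}_2(\mathcal O_K)$ with the following properties.*

1. *Every real embedding of $K$ maps $\Sigma_0$ onto a cocompact lattice in $\mathrm{SL}_2(\mathbb R)$.*
2. *The resulting hyperbolic structures all induce the same orientation of the surface.*
3. *The group $\Sigma_0\cap\mathrm{SL}_2(\mathbb Z)$ is Zariski-dense in $\mathrm{SL}_2$.*

By contrast, only eleven cocompact triangle groups are conjugate into $\mathrm{PSL}_2$ of a totally real field [CC]. Theorem C lets us remove the exception in [A3].

**Theorem D.** *For every $n\ge2$, the group $\mathrm{Sp}_{2n}(\mathbb Z)$ contains the image of a Zariski-dense maximal representation of a surface group. Hence, by [A3], so does every lattice in $\mathrm{Sp}_{2n}(\mathbb R)$.*

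The method also applies to some uniform lattices.

**Theorem E.** *Let $\mathcal G$ be a connected noncompact Lie group with trivial centre whose complexified Lie algebra is simple of type $B_n$ or $C_n$ $(n\ge2)$, $G_2$, $F_4$ or $E_8$. Every arithmetic lattice in $\mathcal G$, uniform or not, contains a Zariski-dense surface group.*

We do not treat nonarithmetic lattices or the remaining uniform lattices, and we give no bound on the genus.

### Method

Douba [D] obtains a closed surface by gluing a group $\Delta$ to a conjugate $\tau\Delta\tau^{-1}$. Here $\tau$ centralises the boundary subgroup of $\Delta$, and it is found in a cusp stabiliser of the ambient lattice. We use this doubling twice.

In §4 we shear a cover of the modular surface by a unit of $K$. This opens the cusp into a closed geodesic, as in Thurston [Th, §3.4]. The cusp stabiliser in $\mathrm{PGL}_2(\mathcal O_K)$ then contains a reflection centralising the boundary element, and doubling gives Theorem C.

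In §3 we double by an element that is small and rational, whereas Douba's is large and integral. Smallness keeps the representation faithful. Rationality keeps it integral on a finite cover. Repeating this enlarges the Zariski closure until it is all of $G$.

This second step is a form of Johnson–Millson bending. The bending constructions of thin groups in [BL, LT, A1, A3] use centralising elements of the lattice itself, which we do not need. Related uses of finite covers in combination theorems appear in [BC, DT].

## 2. Domination and its stability

Write $\sigma_1(g)\ge\sigma_2(g)\ge\cdots$ for the singular values of a matrix $g$. Let $\pi:G(\mathbb R)\to \mathrm{GL}_d(\mathbb R)$ be a continuous representation, with $d\geq 2$. Let $\Sigma<G(\mathbb R)$ have a finite symmetric generating set $X$, with word length $|\cdot|$. We call $\Sigma$ *$\pi$-dominated* if there are $C,\mu>0$ with
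$$\frac{\sigma_2}{\sigma_1}(\pi(u))\le Ce^{-\mu|u|}\qquad(u\in\Sigma).$$
This property does not depend on $X$ or on the inner product, and it passes to finite-index subgroups. It is equivalent to $\pi|_\Sigma$ being projective Anosov; see [BPS].

For $u\in\Sigma$, the singular value decomposition gives unit vectors $a_u,b_u$ such that, in operator norm,
$$\Big\|\frac{\pi(u)}{\|\pi(u)\|}-a_ub_u^{T}\Big\|=\frac{\sigma_2}{\sigma_1}(\pi(u)).$$
We use the following transversality estimate. It is [BPS, Lemma 2.5], applied to the sequence of letters of a geodesic word.

**Fact 2.1.** *If $\Sigma$ is $\pi$-dominated, there are $\kappa\in(0,1]$ and $L_0$ such that $|\langle b_u,a_{u'}\rangle|\ge\kappa$ whenever $|u|,|u'|\ge L_0$ and $|uu'|=|u|+|u'|$.*

The next lemma allows each letter of a word to be perturbed independently. It is a version of the local-to-global principle of [KLP] and the avalanche principle of [GS].

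**Lemma 2.2.** *Let $\Sigma$ be $\pi$-dominated. There are $\delta>0$ and $L\ge1$ with the following property. If $x_1\cdots x_n$ is a geodesic word in $X$ and $\|y_i-\pi(x_i)\|<\delta$ for all $i$, then*
$$\frac{\sigma_2}{\sigma_1}(y_1\cdots y_n)\le 2^{-\lfloor n/L\rfloor}.$$

*Proof.* Put $\eta=\kappa^2/64$. Choose an integer $L\ge L_0$ such that $(\sigma_2/\sigma_1)(\pi(u))\le\eta/2$ for $|u|\ge L$.

There are finitely many geodesic words with length in $[L,2L)$. So we can choose $\delta$ such that, for each such word $u$, every product $y$ of $\delta$-perturbed letters satisfies
$$\Big\|\frac{y}{\|\pi(u)\|}-a_ub_u^T\Big\|\le\eta .$$

We may assume $n\ge L$. Cut the word into $m=\lfloor n/L\rfloor$ blocks with lengths in $[L,2L)$. Then $y_1\cdots y_n$ is a scalar multiple of a product $g_1\cdots g_m$, where
$$\|g_i-a_ib_i^T\|\le\eta,\qquad |\langle b_i,a_{i+1}\rangle|\ge\kappa$$
for unit vectors $a_i,b_i$.

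Let $\mathcal C_i=\{w:|\langle b_i,w\rangle|\ge\frac\kappa2\|w\|\}$. For a unit vector $w\in\mathcal C_i$ we have $g_iw=\lambda a_i+e$, with $|\lambda|\ge\kappa/2$ and $\|e\|\le\eta$. Hence $\|g_iw\|\ge\kappa/4$. If $i>1$, then also
$$|\langle b_{i-1},g_iw\rangle|\ge\kappa|\lambda|-\eta\ge\tfrac\kappa2(|\lambda|+\eta)\ge\tfrac\kappa2\|g_iw\|,$$
so $g_i\mathcal C_i\subset\mathcal C_{i-1}$.

It follows that $\sigma_1(g_1\cdots g_m)\ge(\kappa/4)^m$. On the other hand, $\|\wedge^2g_i\|\le(1+\eta)\eta\le2\eta$. Since $(\sigma_2/\sigma_1)(g)=\|\wedge^2g\|/\|g\|^2$, we obtain
$$\frac{\sigma_2}{\sigma_1}(g_1\cdots g_m)\le\Big(\frac{32\eta}{\kappa^2}\Big)^m=2^{-m}.\qquad\blacksquare$$

## 3. Doubling by a small rational element

In this section $G$ is a connected almost $\mathbb Q$-simple group and $\Gamma<G(\mathbb Q)$ is arithmetic. The Lie algebra $\mathfrak g$ of $G$ is a simple Lie algebra over $\mathbb Q$. We write $\mathfrak g^\gamma$ for the fixed space of $\mathrm{Ad}(\gamma)$.

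For $\Delta<G(\mathbb Q)$, let $\mathfrak l(\Delta)\subset\mathfrak g$ be the Lie algebra of the Zariski closure of $\Delta$. Let $\mathfrak p(\Delta)$ be the largest perfect subalgebra of $\mathfrak l(\Delta)$, that is, the last term of its derived series. Both algebras are normalised by $\Delta$, and both are unchanged on passing to a finite-index subgroup.

A *virtual deformation* of a surface group $\Sigma<G(\mathbb R)$ is a group $\rho(\Sigma')$, where $\Sigma'<\Sigma$ has finite index and $\rho$ is an injective homomorphism joined to the inclusion by a path in $\mathrm{Hom}(\Sigma',G(\mathbb R))$. This relation is transitive.

**Proposition 3.1.** *Let $\Sigma<\Gamma$ be a $\pi$-dominated surface group, let $1\ne\gamma\in\Sigma$, and let $Z$ be the identity component of the centraliser of $\gamma$ in $G$. There is an open neighbourhood $U$ of $1$ in $Z(\mathbb R)$ with the following property. For every $t\in U\cap Z(\mathbb Q)$, there is a $\pi$-dominated virtual deformation $\Sigma_t$ of $\Sigma$ such that*
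$$\gamma\in\Sigma_t<\Gamma,\qquad \mathfrak p(\Sigma_t)\supset\mathfrak p(\Sigma)+\mathrm{Ad}(t)\mathfrak p(\Sigma).$$

*Proof.* We may replace $\Sigma$ by any finite-index subgroup containing $\gamma$.

**Step 1: splitting along $\gamma$.** By Scott's theorem [S], $\gamma$ lifts to a simple closed curve in some finite cover of the surface. If this curve separates, pass to a double cover that is connected over each of its two sides. The curve lifts, and its lifts are nonseparating.

So we may assume that $\gamma$ is represented by a nonseparating simple closed curve. Then
$$\Sigma=\langle A,s\mid s\gamma s^{-1}=\gamma'\rangle, \tag{1}$$
where $A$ is the fundamental group of the cut surface and $\gamma,\gamma'\in A$.

**Step 2: arranging that $\mathfrak l(A)\supset\mathfrak p(\Sigma)$.** Define $\chi:\Sigma\to\mathbb Z$ by $\chi(A)=0$ and $\chi(s)=1$. Put
$$A_n=\langle s^jAs^{-j}:0\le j<n\rangle.$$
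The identity components of the Zariski closures of the $A_n$ increase with $n$. They therefore equal a fixed group $M$ for large $n$. This group is normalised by $A$. It is also normalised by $s$, because $sA_ns^{-1}\subset A_{n+1}$. So $M$ is normal in the Zariski closure $\overline\Sigma$.

Each $A_n$ has finite image in the linear group $\overline\Sigma/M$. Each element of $\ker\chi$ is conjugate into some $A_n$. Hence the image of $\ker\chi$ is a torsion group. It is finite, since the image of $\Sigma$ is virtually torsion-free by Selberg's lemma.

The image of $\Sigma$ is therefore virtually cyclic, so $\mathfrak l(\Sigma)/\mathrm{Lie}(M)$ is abelian. Thus $\mathfrak l(A_n)\supset\mathfrak p(\Sigma)$ for large $n$.

The group $\chi^{-1}(n\mathbb Z)$ of the $n$-fold cyclic cover has a splitting of the form (1), with vertex group $A_n$, stable letter $s^n$ and the same $\gamma$. Replacing $\Sigma$ by this group, we may assume
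$$\mathfrak l(A)\supset\mathfrak p(\Sigma),\qquad\text{and hence}\qquad \mathfrak l(s^{-1}As)\supset\mathfrak p(\Sigma). \tag{2}$$

**Step 3: the neighbourhood.** Let $X$ consist of $s^{\pm1}$ and a finite symmetric generating set of $A$. Take $\delta$ and $L$ from Lemma 2.2. Choose a path-connected open neighbourhood $U$ of $1$ in $Z(\mathbb R)$ such that, for $t\in U$,
$$\|\pi(st^{\pm1})-\pi(s)\|<\delta,\qquad\|\pi(t^{\pm1}s^{-1})-\pi(s^{-1})\|<\delta .$$
The cover constructed next depends on $t$, but $U$ has already been fixed.

**Step 4: the double.** Fix $t\in U\cap Z(\mathbb Q)$ and put
$$\Sigma_1=\Sigma\cap t^{-1}\Gamma t.$$
This subgroup contains $\gamma$. It has finite index in $\Sigma$ because $G(\mathbb Q)$ commensurates $\Gamma$.

Geometrically, we now cut the surfaces of $\Sigma_1$ and $t\Sigma_1t^{-1}$ along $\gamma$ and glue them crosswise. Here is the precise construction.

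Let $\Omega=\Sigma_1\backslash\Sigma$, with base point $o$. The group $\Sigma$ acts on the right on $\Omega\times\{\pm1\}\times G(\mathbb R)$ by
$$(\omega,e,g)u=(\omega u,e,gu).$$
Define an involution $J$ of this set by
$$J(o,e,g)=(o,-e,gt^{e}),\qquad J(\omega,e,g)=(\omega,e,g)\quad(\omega\ne o).$$
It commutes with the action of $\gamma$, since $o\gamma=o$ and $t\gamma=\gamma t$.

By (1), we obtain a new right action $*$ of $\Sigma$ if we let $A$ act as before and let $s$ act by its old action followed by $J$. The new action commutes with left multiplication on $G(\mathbb R)$, and it descends to the finite set $\Omega\times\{\pm1\}$.

Let $\Sigma'$ be the stabiliser of $(o,1)$. The formula
$$(o,1,g)*u=(o,1,g\rho(u))$$
defines a homomorphism $\rho:\Sigma'\to G(\mathbb R)$. Keeping $\Omega$ fixed and moving $t$ to $1$ inside $U$ joins $\rho$ to the inclusion. Put $\Sigma_t=\rho(\Sigma')$.

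**Step 5: integrality.** Write $u\in\Sigma'$ as a word in $X$. Then $\rho(u)$ is obtained by inserting $t,t^{-1},t,t^{-1},\dots$ into this word. The number of insertions is even, because the sign returns to $1$. Each insertion occurs at a place where the prefix of the original word lies in $\Sigma_1$. Hence
$$\rho(u)=u_0\,(tu_1t^{-1})\,u_2\,(tu_3t^{-1})\cdots u_{2m}\qquad\text{with all }u_i\in\Sigma_1 .$$
Both $\Sigma_1$ and $t\Sigma_1t^{-1}$ lie in $\Gamma$, so $\Sigma_t<\Gamma$.

**Step 6: faithfulness and domination.** Take the word for $u$ to be geodesic. In $\rho(u)$, letters from $A$ are unchanged. Each letter $s$ is unchanged or becomes $st^{\pm1}$. Each letter $s^{-1}$ is unchanged or becomes $t^{\pm1}s^{-1}$. By Lemma 2.2,
$$\frac{\sigma_2}{\sigma_1}(\pi(\rho(u)))\le2^{-\lfloor|u|/L\rfloor}.$$
So $\ker\rho$ is finite, and hence trivial. Word lengths in $\Sigma'$ and $\Sigma$ are comparable, so $\Sigma_t$ is $\pi$-dominated.

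**Step 7: the Zariski closure.** If $a\in A\cap\Sigma_1$, then $a\in\Sigma'$ and $\rho(a)=a$. In particular $\gamma\in\Sigma_t$.

If $b\in s^{-1}As\cap\Sigma_1$, the new action of $b$ is $J$, then the old action of $b$, then $J$. It sends
$$(o,1,1)\mapsto(o,-1,t)\mapsto(o,-1,tb)\mapsto(o,1,tbt^{-1}).$$
So $b\in\Sigma'$ and $\rho(b)=tbt^{-1}$.

By (2), $\mathfrak l(\Sigma_t)$ contains $\mathfrak p(\Sigma)$ and $\mathrm{Ad}(t)\mathfrak p(\Sigma)$. Both are perfect, so both lie in $\mathfrak p(\Sigma_t)$. $\blacksquare$

**Theorem 3.2.** *Let $\Sigma<\Gamma$ be a $\pi$-dominated surface group and let $1\ne\gamma\in\Sigma$. Suppose that $\mathfrak p(\Sigma)$ and $\mathfrak g^\gamma$ generate the Lie algebra $\mathfrak g$. Then $\Gamma$ contains a Zariski-dense $\pi$-dominated virtual deformation of $\Sigma$.*

*Proof.* Consider the $\pi$-dominated virtual deformations $\Sigma_*$ of $\Sigma$ with $\gamma\in\Sigma_*<\Gamma$ and $\mathfrak p(\Sigma_*)\supset\mathfrak p(\Sigma)$. Choose one for which $\mathfrak p_*=\mathfrak p(\Sigma_*)$ has maximal dimension.

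Apply Proposition 3.1 to $\Sigma_*$. By maximality, $\mathrm{Ad}(t)\mathfrak p_*=\mathfrak p_*$ for all $t\in U\cap Z(\mathbb Q)$. The rational points of a connected linear algebraic $\mathbb Q$-group are dense in its real points [PR, Theorem 7.7]. Hence $\mathrm{Lie}(Z)=\mathfrak g^\gamma$ normalises $\mathfrak p_*$.

The subalgebra $\mathfrak p(\Sigma)\subset\mathfrak p_*$ also normalises $\mathfrak p_*$. So $\mathfrak p_*$ is an ideal of $\mathfrak g$. It is nonzero, because a surface group is not virtually solvable. Thus $\mathfrak p_*=\mathfrak g$. $\blacksquare$

## 4. Closed surfaces in Hilbert modular groups

Fix an integer $N\ge2$ and a parameter $\varepsilon\ne0,1$. Let $T(z)=z+1$, and define Möbius involutions
$$x_0(z)=-\frac1{\varepsilon z},\qquad x_1(z)=\frac{z-1}{2z-1},\qquad x_{N+1}(z)=N-\frac1{z-N},$$
and $x_j=T^{j-1}x_1T^{1-j}$ for $2\le j\le N$. The elements $x_1,\dots,x_{N+1}$ lie in $\mathrm{PSL}_2(\mathbb Z)$.

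We have $x_N\cdots x_1=T^N(T^{-1}x_1)^N$. In the coordinate $1/z$, the map $T^{-1}x_1$ is translation by $-2$. It follows that
$$w:=x_{N+1}\cdots x_1x_0\quad\text{is the map}\quad z\mapsto\varepsilon z+3N .$$
Its finite fixed point is $z_0=3N/(1-\varepsilon)$. The involution
$$r(z)=2z_0-z$$
commutes with $w$. For real $\varepsilon$, the element $r\in\mathrm{PGL}_2(\mathbb R)$ acts on the upper half-plane $\mathbb H^2$ as the reflection in the line $\operatorname{Re}z=z_0$.

**Lemma 4.1.** *If $\varepsilon>0$ and $\varepsilon\ne1$, then $\Delta=\langle x_0,\dots,x_{N+1},r\rangle$ is a cocompact discrete subgroup of $\mathrm{PGL}_2(\mathbb R)$.*

*Proof.* Consider the ideal polygon with consecutive vertices
$$(v_0,v_1,\dots,v_{N+1},v_{N+2})=(\infty,0,1,\dots,N,\infty).$$
For $0\leq i\leq N+1$, let $H_i$ be the open half-plane beyond the side $v_iv_{i+1}$. These half-planes are pairwise disjoint. The map $x_i$ is a half-turn exchanging $v_i$ and $v_{i+1}$, so $x_iH_j\subset H_i$ for $j\ne i$.

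Define
$$D_0=\{\operatorname{Re}z\ge z_0\}\ \text{ if }\varepsilon<1,\qquad D_0=\{\operatorname{Re}z\le z_0\}\ \text{ if }\varepsilon>1.$$
Put $D_{i+1}=x_iD_i$, so that $D_{N+2}=wD_0=D_0$.

- If $\varepsilon<1$, then $z_0>N$, so $D_0\subset H_{N+1}$. By induction, $D_{i+1}\subset H_i$ for $0\le i\le N$.
- If $\varepsilon>1$, then $z_0<0$, so $D_{N+2}\subset H_0$. By descending induction, $D_i\subset H_i$ for $1\le i\le N+1$.

In both cases $D_0,\dots,D_{N+1}$ are pairwise disjoint. They occur in counterclockwise order around their complement $C$, which is convex.

Take $q_0\in\partial D_0$ and put $q_{i+1}=x_iq_i$. Then $q_i\in\partial D_i$ and $q_{N+2}=wq_0$. The counterclockwise direction on $\partial C$ runs up the line $\partial D_0$ if $\varepsilon<1$, and down it if $\varepsilon>1$. In both cases $wq_0$ precedes $q_0$. Hence $q_0,\dots,q_{N+2}$ are the consecutive vertices of a compact convex polygon $Q$.

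The map $x_i$ is the half-turn about the midpoint of the side $q_iq_{i+1}$. The map $r$ is the reflection in the remaining side $q_{N+2}q_0$.

Let $\theta$ be the angle sum of $Q$. The polygons
$$Q,\quad x_0Q,\quad x_0x_1Q,\quad\dots,\quad x_0\cdots x_{N+1}Q=w^{-1}Q$$
are successively adjacent around $q_0$, and they contribute each angle of $Q$ once. The first side in this fan is $[q_0,wq_0]$ and the last is $[q_0,w^{-1}q_0]$. These point in opposite directions, so $\theta$ is an odd multiple of $\pi$.

As $q_0\to\infty$ along $\partial D_0$, each $q_i$ tends to $v_i$. So the angles at $q_1,\dots,q_{N+1}$ tend to zero. The other two angles are at most $\pi$. For $q_0$ high enough we get $\theta<3\pi$, and therefore $\theta=\pi$.

Folding each side $q_iq_{i+1}$ by $x_i$ thus gives a compact hyperbolic disc with $N+2$ cone points of angle $\pi$ and smooth geodesic boundary. Make this boundary a mirror. By Poincaré's polygon theorem, $\Delta$ is the group of the resulting compact orbifold. It is discrete, with fundamental domain $Q$. $\blacksquare$

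*Proof of Theorem C.* By Dirichlet's theorem, $\mathcal O_K$ has a unit of infinite order. Let $\varepsilon$ be its square. Choose an integer $N\ge2$ that is divisible by $1-\varepsilon$ in $\mathcal O_K$, for example twice the absolute value of its norm.

Then $z_0\in\mathcal O_K$. The formulas above therefore define a subgroup $\Delta$ of $\mathrm{GL}_2(\mathcal O_K)/\mathcal O_K^\times$. At every real place, $\varepsilon$ is positive and different from $1$. By Lemma 4.1, every real embedding maps $\Delta$ isomorphically onto a cocompact discrete group.

Let $\Gamma_0<\mathrm{SL}_2(\mathcal O_K)$ be torsion-free and of finite index. It embeds in $\mathrm{GL}_2(\mathcal O_K)/\mathcal O_K^\times$ with finite index, since the unit group modulo squares is finite. Put $\Sigma_0=\Gamma_0\cap\Delta$. This is a surface group satisfying (1).

By ping-pong with the half-planes $H_i$, the group $\langle x_1,\dots,x_{N+1}\rangle<\mathrm{PSL}_2(\mathbb Z)$ is a free product of at least three groups of order two. So $\Sigma_0\cap\mathrm{SL}_2(\mathbb Z)$ contains a nonabelian free group. This gives (3).

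Finally, the actions of $\Sigma_0$ on $\partial\mathbb H^2$ at two real places are conjugate by a homeomorphism of the circle. This homeomorphism fixes the attracting point of every nontrivial element of $\Sigma_0\cap\mathrm{SL}_2(\mathbb Z)$. It has more than two fixed points, so it preserves orientation. This gives (2). $\blacksquare$

## 5. Three sufficient conditions

Let $k$ be a number field, $G'$ a connected semisimple $k$-group, and $H$ a $k$-form of $\mathrm{SL}_2$. Call a $k$-homomorphism $\varphi:H\to G'$ *even* if it is nontrivial and $\varphi(-1)$ is central.

**Lemma 5.1.** *If $\varphi$ is even and $h\in H(k)$ is semisimple, then $d\varphi(\mathrm{Lie}\,H)$ and $(\mathfrak g')^{\varphi(h)}$ generate $\mathfrak g'=\mathrm{Lie}\,G'$ as a Lie algebra over $\mathbb Q$.*

*Proof.* Both are $k$-subspaces, so the $\mathbb Q$-subalgebra they generate is a $k$-subalgebra. We may therefore extend scalars from $k$ to $\bar k$.

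Then $\mathfrak g'$ is a sum of irreducible $\mathrm{SL}_2$-modules on which $-1$ acts trivially. Each has a nonzero vector of weight zero for a maximal torus containing $h$. This vector is fixed by $\varphi(h)$ and generates the module. $\blacksquare$

We write $R_{k/\mathbb Q}$ for restriction of scalars, and $\mathrm{SL}_1(B)$ for the norm-one group of a quaternion algebra $B$.

**Proposition 5.2.** *Let $G$ be connected and almost $\mathbb Q$-simple. Suppose that one of the following holds.*

**(I)** *$G=R_{k/\mathbb Q}G'$ with $k$ totally real, and there is an even $k$-homomorphism $\mathrm{SL}_1(B)\to G'$, where $B$ is a quaternion division algebra over $k$ split at exactly one real place. The choice $k=\mathbb Q$, $G'=G$ is allowed.*

**(II)** *$G=R_{K/\mathbb Q}G'$, where $K\ne\mathbb Q$ has a real place, and there is an even $K$-homomorphism $\mathrm{SL}_2\to G'$.*

**(III)** *For some totally real field $K\ne\mathbb Q$, there is a $\mathbb Q$-embedding $\psi:R_{K/\mathbb Q}\mathrm{SL}_2\to G$ with $\psi(-1)$ central. Moreover, some nonzero real representation $V$ of $G(\mathbb R)$ restricts to a direct sum of standard representations of the factors of $\mathrm{SL}_2(\mathbb R)^{[K:\mathbb Q]}$.*

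*Then every arithmetic subgroup $\Gamma<G(\mathbb Q)$ contains a Zariski-dense Anosov surface group.*

*Proof.* In cases (I) and (II), let $\psi$ be the restriction of scalars of the given homomorphism.

In case (I), let $\Sigma_0$ be a torsion-free arithmetic subgroup of $\mathrm{SL}_1(B)$. It is a cocompact lattice in $\mathrm{SL}_2(\mathbb R)$ at the split place. It is Zariski-dense in $R_{k/\mathbb Q}\mathrm{SL}_1(B)$ by Borel's density theorem. In cases (II) and (III), take $\Sigma_0$ from Theorem C.

The map $\psi$ has finite kernel, so it is injective on $\Sigma_0$. Since $\psi$ is defined over $\mathbb Q$, we may replace $\Sigma_0$ by a finite-index subgroup so that $\Sigma:=\psi(\Sigma_0)$ lies in $\Gamma$. We check the hypotheses of Theorem 3.2.

*Domination.* If $\Sigma_0$ is a cocompact lattice at a real place $v$, then its orbit map to $\mathbb H^2$ is a quasi-isometry. So there are $c,c'>0$ with
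$$\log\sigma_1(v(u))\ge c|u|-c'\qquad(u\in\Sigma_0).\tag{3}$$

In cases (I) and (II), fix such a place $v$. Let $V$ be the adjoint representation of the factor of $G(\mathbb R)$ at $v$. This is a nontrivial representation of $\mathrm{SL}_2(\mathbb R)$. For a suitable inner product, the singular values of $\psi(u)$ on $V$ are $\sigma_1(v(u))^j$, where $j$ runs over the weights. If $m$ is the multiplicity of the top weight, then $\sigma_m/\sigma_{m+1}\ge\sigma_1(v(u))$.

In case (III), the singular values on $V$ come in pairs $\sigma_1(v(u))^{\pm1}$, and (3) holds at every place $v$. With $m=\frac12\dim V$, we get $\sigma_m/\sigma_{m+1}\ge\min_v\sigma_1(v(u))^2$.

In all cases, (3) shows that $\Sigma$ is $\pi$-dominated for $\pi=\wedge^mV$.

*Generation.* In case (I), $\mathfrak p(\Sigma)$ is the image of the Lie algebra of $\mathrm{SL}_1(B)$. Apply Lemma 5.1 to any $h\in\Sigma_0\setminus\{1\}$.

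In cases (II) and (III), the restriction of $\psi$ to the $\mathbb Q$-subgroup $\mathrm{SL}_2\subset R_{K/\mathbb Q}\mathrm{SL}_2$ is an even $\mathbb Q$-homomorphism to $G$. By Theorem C(3), $\mathfrak p(\Sigma)$ contains $d\psi(\mathfrak{sl}_2(\mathbb Q))$. Apply Lemma 5.1 over $\mathbb Q$ to any nontrivial $h\in\Sigma_0\cap\mathrm{SL}_2(\mathbb Z)$.

In each case $h$ is hyperbolic, hence semisimple. So $\mathfrak p(\Sigma)$ and $\mathfrak g^{\psi(h)}$ generate $\mathfrak g$, and Theorem 3.2 applies with $\gamma=\psi(h)$. $\blacksquare$

## 6. Proof of Theorem A

We show that $G$ satisfies (I), (II) or (III). We use two structural results.

- **Hasse principle** (Kneser, Harder, Chernousov; [PR, Theorem 6.6]). For a simply connected semisimple group $G'$ over a number field $k$, the map $H^1(k,G')\to\prod_{v\mid\infty}H^1(k_v,G')$ is bijective.
- **Split subgroups** (Borel–Tits [BT, Théorème 7.2]). If the relative root system $\Phi$ of a semisimple group is reduced, then a maximal split torus is a maximal torus of a split subgroup with root system $\Phi$.

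Recall also that if $q$ is an indefinite anisotropic ternary form over $\mathbb Q$, then $\mathrm{Spin}(q)\cong\mathrm{SL}_1(B)$ for an indefinite quaternion division algebra $B$. So an even homomorphism $\mathrm{Spin}(q)\to G$ gives (I).

Let $S$ be a maximal $\mathbb Q$-split torus of $G$. Its root system $\Phi$ is nonempty and irreducible. Write $G=R_{k/\mathbb Q}G'$ with $G'$ absolutely almost simple. Then $\Phi$ is also the relative root system of $G'$ over $k$.

### Case 1: $\Phi$ is not reduced

Choose $\alpha$ with $\alpha,2\alpha\in\Phi$. For $\beta\in\{\alpha,2\alpha\}$, the graded Jacobson–Morozov theorem gives a rational $\mathfrak{sl}_2$-triple $(e_\beta,h_\beta,f_\beta)$ with $e_\beta\in\mathfrak g_\beta$, $h_\beta\in\mathfrak g_0$ and $f_\beta\in\mathfrak g_{-\beta}$. Integrate it to $\varphi_\beta:\mathrm{SL}_2\to G$.

The image of the diagonal torus is split and centralises $S$, so it lies in $S$. For $y\in\mathrm{Lie}(S)$, the Killing form satisfies
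$$(h_\beta,y)=\beta(y)\,(e_\beta,f_\beta).$$
This form is nondegenerate on $\mathrm{Lie}(S)$, so $h_\alpha$ and $h_{2\alpha}$ are proportional. Since $\beta(h_\beta)=2$, we get $h_\alpha=2h_{2\alpha}$. Hence
$$\varphi_\alpha(-1)=\varphi_{2\alpha}(-1)^2=1,$$
and $\varphi_\alpha$ descends to a homomorphism $\bar\varphi:\mathrm{PGL}_2\to G$.

Let $(c_\sigma)$ be a Galois cocycle in $\mathrm{PGL}_2$ representing an indefinite quaternion division algebra $B$ over $\mathbb Q$. It is trivial over $\mathbb R$. By the Hasse principle, $\bar\varphi(c_\sigma)=g^{-1}\sigma(g)$ for some $g\in G(\overline{\mathbb Q})$.

The map $F(x)=g\bar\varphi(x)g^{-1}$ satisfies
$$\sigma(F(x))=F\big(c_\sigma\,\sigma(x)\,c_\sigma^{-1}\big).$$
So $F$ is a $\mathbb Q$-homomorphism from the twisted group $\mathrm{SL}_1(B)/\{\pm1\}$ to $G$. This gives (I).

### Case 2: $\Phi$ is reduced of rank at least two

Let $G_0\supset S$ be a split subgroup with root system $\Phi$. Let $q=\langle1,1,-3\rangle$, which is indefinite and anisotropic.

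Suppose $\Phi\ne B_2$. Then $\Phi$ has a closed subsystem of type $A_2$: take the long roots in $G_2$, and a subdiagram in the other cases. The composite
$$\mathrm{Spin}(q)\to\mathrm{SO}(q)\subset\mathrm{SL}_3\to G_0\subset G$$
is nontrivial and kills $-1$, so it is even.

Suppose $\Phi=B_2$. The form $f=q\perp\langle-1,-1\rangle$ is split, so there is an isogeny $\mathrm{Spin}(f)\to G_0$. Under $\mathrm{Spin}(q)\to\mathrm{Spin}(f)\to G_0$, the element $-1$ maps into the centre of $G_0$. That centre lies in $S$ and is killed by every root in $\Phi$. It therefore acts trivially on $\mathfrak g$, and the homomorphism is even.

In both cases (I) holds.

### Case 3: $\Phi=A_1$ and $k\ne\mathbb Q$

The split subgroup of $G'$ gives a nontrivial $k$-homomorphism $\mathrm{SL}_2\to G'$. Its weights on $\mathfrak g'$ are $0$ and $\pm2$, so it is even. If $k$ has a real place, then (II) holds.

Suppose $k$ is totally imaginary. Complex conjugation permutes the embeddings of $k$ in cycles of length two. By Chebotarev's theorem, there are two rational primes above which all local degrees of $k$ equal two.

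Let $B$ be the quaternion algebra over $\mathbb Q$ ramified exactly at these two primes. It is an indefinite division algebra, and $B\otimes k\cong M_2(k)$. The composite
$$\mathrm{SL}_1(B)\to R_{k/\mathbb Q}\mathrm{SL}_2\to G$$
is even. So (I) holds, with base field $\mathbb Q$.

### Case 4: $\Phi=A_1$ and $k=\mathbb Q$

The Tits index of $G$ has a single distinguished vertex, whose coefficient in the highest root is one. By Tits's classification over number fields [Ti, Table II], and since $G\not\cong\mathrm{SL}_2$, the group $G$ is one of the following.

**(a)** $\mathrm{Spin}(f)$, where $f$ has Witt index one and dimension at least five.

**(b)** $\mathrm{SL}_2(D)$, where $D$ is a central division algebra over $\mathbb Q$ of degree $d\ge2$.

**(c)** The special unitary group of the form $x_1^*y_2-x_2^*y_1$ on $D^2$. Here $D$ is a central division algebra of degree $d\ge2$ over a quadratic field $E$, and $*$ is an involution of the second kind.

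(The index of type $E_7$ with this property does not occur over number fields. Type $C_2=B_2$ is included in (a).)

In case (a), $f$ has a subform $\langle1,-1,a,b\rangle$ with $a,b$ nonzero integers and $-ab$ not a square. Choose an odd prime $p\nmid ab$ modulo which $-ab$ is not a square. Choose $c=\pm p$ with $ac<0$.

The hyperbolic plane represents $c$, so $q=\langle a,b,c\rangle$ is a subform of $f$. It is indefinite, and it is anisotropic over $\mathbb Q_p$. The inclusion $\mathrm{Spin}(q)\subset\mathrm{Spin}(f)$ gives (I).

In case (b), put $W=D$. In case (c), put $W=\{x\in D:x^*=x\}$. Elements of $W$ have reduced characteristic polynomials of degree $d$ with rational coefficients. We claim that $W\otimes\mathbb R$ contains an element whose polynomial has either $d$ distinct real roots or no real root.

- In case (b), and in case (c) with $E$ real, $W\otimes\mathbb R$ is identified with $M_d(\mathbb R)$ or with the $\frac d2\times\frac d2$ matrices over Hamilton's quaternions. Take a real diagonal matrix with distinct entries, or the scalar matrix $i$, respectively.
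- In case (c) with $E$ imaginary, $W\otimes\mathbb R$ consists of the matrices in $M_d(\mathbb C)$ that are self-adjoint for a diagonal Hermitian form. Take a real diagonal matrix with distinct entries.

Both conditions on the roots are open, so some $x\in W$ satisfies one of them. Since $D$ is a division algebra, $K=\mathbb Q[x]$ is a field. It is totally real or totally imaginary, and $K\ne\mathbb Q$ because $d\ge2$.

The inclusion $K\subset D$ gives an embedding $\psi:R_{K/\mathbb Q}\mathrm{SL}_2\to G$ with $\psi(-1)=-1$. In case (c), its image preserves the form because the elements of $K$ commute and are fixed by $*$.

If $K$ is totally imaginary, the argument of Case 3 gives (I). If $K$ is totally real, then (III) holds with $V=(D\otimes_{\mathbb Q}\mathbb R)^2$.

These cases are exhaustive. Proposition 5.2 now proves Theorem A. $\blacksquare$

## 7. The remaining proofs

*Proof of Corollary B.* Let $\Lambda$ be the lattice. There is a simply connected almost $\mathbb Q$-simple group $G$ and a surjection $G(\mathbb R)\to\mathcal G$ with compact kernel that maps an arithmetic subgroup onto a group commensurable with $\Lambda$; see [M, Chapter 5].

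Since $\Lambda$ is nonuniform, $G$ is $\mathbb Q$-isotropic. By hypothesis $G\not\cong\mathrm{SL}_2$. The surface group given by Theorem A is discrete and torsion-free, so it injects into $\mathcal G$. Its image is Zariski-dense, and a finite-index subgroup of the image lies in $\Lambda$. $\blacksquare$

*Proof of Theorem D.* Choose a totally real field $K$ of degree $n$. The form $\mathrm{Tr}_{K/\mathbb Q}(x_1y_2-x_2y_1)$ is a rational symplectic form on $K^2$. It gives an embedding $\psi:R_{K/\mathbb Q}\mathrm{SL}_2\to\mathrm{Sp}_{2n}$ satisfying (III), with $V$ the standard representation.

Over $\mathbb R$, this symplectic space is the orthogonal sum of $n$ standard symplectic planes, one for each place of $K$. By Theorem C, $\Sigma_0$ acts on these planes by Fuchsian representations that all induce the same orientation. The Toledo invariant is additive under such sums, so $\psi|_{\Sigma_0}$ is maximal.

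Maximality is preserved by restriction to finite-index subgroups and by continuous deformation [BIW]. The Zariski-dense subgroup of $\mathrm{Sp}_{2n}(\mathbb Z)$ constructed in Proposition 5.2 is a virtual deformation of $\psi(\Sigma_0)$. It is therefore the image of a maximal representation. $\blacksquare$

*Proof of Theorem E.* By Corollary B, we may assume that the lattice is uniform. It then arises from $R_{k/\mathbb Q}G'$, where $k$ is totally real and $G'$ is simply connected, absolutely almost simple and $k$-anisotropic. The group $G'$ is noncompact at exactly one real place $v$.

It suffices to find an even $k$-homomorphism $\mathrm{SL}_1(B)\to G'$ with $B$ split at $v$. Indeed, $B$ is then a division algebra because $G'$ is anisotropic. It ramifies at the other real places because $G'$ is compact there. So (I) holds, and we conclude as in Corollary B.

*Types $B_n$ and $C_2$.* Here $G'=\mathrm{Spin}(f)$. Use $\mathrm{Spin}(q)$ for a ternary subform $q$ that is indefinite at $v$.

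*Type $C_n$, $n\ge3$.* Here $G'$ is the unitary group of a Hermitian form $\langle a_1,\dots,a_n\rangle$ over a quaternion algebra $D$, with $a_i\in k$. If $D$ splits at $v$, use the diagonal copy of $\mathrm{SL}_1(D)$. Otherwise, after reordering, $q=\langle a_1,a_2,a_3\rangle$ is indefinite at $v$. Use $\mathrm{Spin}(q)\to\mathrm{SO}(q)\subset G'$.

*Types $G_2$, $F_4$, $E_8$.* These groups are simply connected and equal to their automorphism groups. By the Hasse principle, a $k$-form is determined by its real forms. It therefore suffices to construct one $k$-form with the same real forms as $G'$ that has the required homomorphism.

Take a Chevalley basis. Let $\mathfrak u$ be the compact $\mathbb Q$-form spanned by the elements $ih_\alpha$, $e_\alpha-e_{-\alpha}$ and $i(e_\alpha+e_{-\alpha})$.

The real form at $v$ is the twist of $\mathfrak u\otimes\mathbb R$ by an involution $\vartheta$. This involution is inner, so we may conjugate it into the maximal torus. It then multiplies each $e_\alpha$ by $\chi(\alpha)$, for a nontrivial sign character $\chi$ of the root lattice. In particular $\vartheta$ is defined over $\mathbb Q$.

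The character $\chi$ is nontrivial on some closed subsystem of type $A_2$. For $F_4$ and $E_8$, this holds because every simple root lies in an $A_2$ subdiagram. For $G_2$, it holds because the long roots span a sublattice of index three.

The three elements $e_\alpha-e_{-\alpha}$ attached to the positive roots of this subsystem span a subalgebra $\mathfrak s\subset\mathfrak u$. It is stable under $\vartheta$, which acts nontrivially on it. Over $\mathbb C$ it is the standard $\mathfrak{so}_3\subset\mathfrak{sl}_3$, so the corresponding homomorphism from $\mathrm{SL}_2$ kills $-1$.

Choose $a\in k$ that is negative at $v$ and positive at the other real places. Twist $\mathfrak u\otimes k$ by $\vartheta$ over $k(\sqrt a)$. The result has the same real forms as $\mathrm{Lie}(G')$. It contains the twist of $\mathfrak s$, which is noncompact at $v$. Integrating this subalgebra gives the required even homomorphism. $\blacksquare$

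## References

[A1] J. Audibert, *Zariski-dense surface groups in non-uniform lattices of split real Lie groups*, arXiv:2206.01123.

[A2] J. Audibert, *Zariski-dense Hitchin representations in uniform lattices*, Math. Ann. 392 (2025), 2933–2967.

[A3] J. Audibert, *Maximal representations in lattices of the symplectic group*, arXiv:2307.06791.

[ADLM] J. Audibert, S. Douba, G.-S. Lee and L. Marquis, *Zariski-closures of linear reflection groups*, arXiv:2504.01494.

[BC] M. Baker and D. Cooper, *A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds*, J. Topol. 1 (2008).

[BIW] M. Burger, A. Iozzi and A. Wienhard, *Surface group representations with maximal Toledo invariant*, Ann. of Math. 172 (2010).

[BL] S. Ballas and D. D. Long, *Constructing thin subgroups of SL(n+1,R) via bending*, arXiv:1809.02689.

[BPS] J. Bochi, R. Potrie and A. Sambarino, *Anosov representations and dominated splittings*, J. Eur. Math. Soc. 21 (2019), 3343–3414.

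[BT] A. Borel and J. Tits, *Groupes réductifs*, Publ. Math. IHÉS 27 (1965).

[CC] F. Calegari and Q. Chen, *Fields of definition for triangle groups as Fuchsian groups*, arXiv:2501.01780.

[CLR] D. Cooper, D. D. Long and A. W. Reid, *Essential closed surfaces in bounded 3-manifolds*, J. Amer. Math. Soc. 10 (1997).

[D] S. Douba, *A hyperbolic lattice in each dimension with Zariski-dense surface subgroups*, arXiv:2207.04255.

[DT] S. Dey and K. Tsouvalas, *Anosov representations of amalgams*, arXiv:2504.21802.

[EZ] S. Edelman-Muñoz and M. Zshornack, *Thin surface subgroups of non-uniform arithmetic lattices in SO⁺(n,1)*, arXiv:2605.11129.

[GS] M. Goldstein and W. Schlag, *Hölder continuity of the integrated density of states for quasi-periodic Schrödinger equations and averages of shifts of subharmonic functions*, Ann. of Math. 154 (2001).

[H] U. Hamenstädt, *Incompressible surfaces in rank one locally symmetric spaces*, Geom. Funct. Anal. 25 (2015), 815–859.

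[KLM] J. Kahn, F. Labourie and S. Mozes, *Surface groups in uniform lattices of some semi-simple groups*, Acta Math. 232 (2024), 79–220.

[KLP] M. Kapovich, B. Leeb and J. Porti, *Morse actions of discrete groups on symmetric spaces*, arXiv:1403.7671.

[KM] J. Kahn and V. Markovic, *Immersing almost geodesic surfaces in a closed hyperbolic three manifold*, Ann. of Math. 175 (2012), 1127–1190.

[KR] J. Kahn and Z. Rao, *Surface subgroups for cocompact lattices of isometries of $\mathbb H^{2n}$*, J. Topol. 19 (2026), e70089.

[LRT] D. D. Long, A. W. Reid and M. Thistlethwaite, *Zariski dense surface subgroups in SL(3,Z)*, Geom. Topol. 15 (2011), 1–9.

[LT] D. D. Long and M. Thistlethwaite, *Zariski dense surface groups in SL(2k+1,Z)*, Geom. Topol. 28 (2024).

[LY] Q. Luo and C. Yu, *Genus two surface subgroups in uniform lattices of $\mathrm{PSL}_n(\mathbb R)$*, arXiv:2612.11594.

[M] D. W. Morris, *Introduction to Arithmetic Groups*, Deductive Press, 2015.

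[PR] V. Platonov and A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.

[S] P. Scott, *Subgroups of surface groups are almost geometric*, J. London Math. Soc. 17 (1978); correction, ibid. 32 (1985).

[Th] W. P. Thurston, *Three-Dimensional Geometry and Topology*, Vol. 1, Princeton University Press, 1997.

[Ti] J. Tits, *Classification of algebraic semisimple groups*, Proc. Sympos. Pure Math. 9, Amer. Math. Soc., 1966, 33–62.
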